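# Rational function progressions of arbitrary length in finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with power-saving error, for the number of configurations $x,\ x+P_1(y)v_1,\dots,\ x+P_k(y)v_k$ in subsets of $\mathbb F_q^D$, where the $P_i$ are rational functions and $k,D$ are arbitrary. It holds for all Laurent polynomials with $1,P_1,\dots,P_k$ linearly independent. It also holds with any number of poles in $\mathbb F_q$, under a separation condition at one pole. The main tool is a Cauchy–Schwarz inequality that differences all terms of a multilinear average simultaneously. We also find an obstruction to Cauchy–Schwarz arguments for a linearly independent four-term progression with three poles.

## 1. Introduction

### Previous results

Bourgain and Chang [BC] counted the progressions $x,x+y,x+y^2$ and $x,x+y,x+1/y$ in subsets of $\mathbb F_p$. They asked for extensions to longer progressions and to rational functions.

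For linearly independent polynomials, Peluse [P] treated all lengths and Kuca [K] all dimensions. He and Shao [HS] extended this to vector polynomials.

For rational functions, Hong and Lim [HL] treated three-term progressions, and Lim [L] treated three-point corners. Hong [H] treated longer patterns whose shifts are all polynomials in a single rational function $\varphi(y)$. He remarked that the existing techniques otherwise appear limited to three terms. To my knowledge, even the qualitative result for $x,\ x+y,\ x+y^2,\ x+1/y$ was open. The difficulty is that differencing makes a rational function more complicated.

### New results

Let $\mathbb F=\mathbb F_q$ have characteristic $p>d\ge1$. Fix $S\subset\mathbb P^1(\mathbb F)$ with $|S|\ge2$. Let $\mathcal L$ be the space of rational functions over $\mathbb F$ whose poles lie in $S$ and have order at most $d$. Averages over $y$ omit $S$. Put $G=\mathbb F^D$, and for a subspace $V$ write $E_Vf(x)=\mathbb E_{v\in V}f(x+v)$.

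Let $a_0=0$ and let $a_1,\dots,a_k\in\mathcal L^D$ be nonzero. Let $V_i$ be the smallest subspace with $a_i\in\mathcal L\otimes V_i$. Call the family *independent* if $\sum_i\xi_i(a_i)$ is nonconstant whenever the functionals $\xi_i\in V_i^*$ are not all zero. For $a_i=P_iv_i$, this says that $1,P_1,\dots,P_k$ are linearly independent. Write
$$\Lambda(f_0,\dots,f_k)=\mathbb E_{x\in G}\mathbb E_y\prod_{i=0}^kf_i(x+a_i(y)).$$
Constants depend only on $d$, $|S|$, $D$ and the number of terms in the pattern.

**Theorem 1.** *Let $a_1,\dots,a_k$ be independent, and assume one of the following.*

- **(A)** *$|S|=2$. For example, the coordinates of the $a_i$ are arbitrary Laurent polynomials.*
- **(B)** *$a_i=P_iv_i$, and there is a point at which every nontrivial linear combination of at most two of the $P_i$ has a pole. For example, the $P_i$ have poles of distinct orders at $\infty$.*
- **(C)** *$D=1$, and the differences $a_i-a_j$, $0\le i<j\le k$, have a common pole.*

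*Then there is $c>0$ such that, for all $1$-bounded $f_0,\dots,f_k:G\to\mathbb C$,*
$$\Lambda(f_0,\dots,f_k)=\mathbb E_xf_0(x)\prod_{i=1}^kE_{V_i}f_i(x)+O(q^{-c}).\tag{1}$$

**Corollary 2.** *Under these hypotheses, a set $A\subset G$ of density $\alpha$ contains $x,x+a_1(y),\dots,x+a_k(y)$ for at least $(\alpha^{k+1}-O(q^{-c}))q^{D+1}$ pairs $(x,y)$. A set with no such configuration of distinct points has size $O(q^{D-c'})$ for some $c'>0$.*

Case (A) contains the polynomial counting theorems of [P, K, HS], up to the value of $c$. It covers $x,\ x+y^{n_1}v_1,\dots,\ x+y^{n_k}v_k$ for any distinct nonzero integers $n_i$, of either sign. Case (C) covers
$$x,\quad x+\frac1{y(y+1)},\quad\dots,\quad x+\frac1{y(y+k)}\qquad(p>k).$$
The common-pole condition in (C) holds for all but an $O(1/q)$ proportion of tuples in $\mathcal L^k$.

For fixed functions in $\mathbb Q(y)$ with rational poles, the requirement $S\subset\mathbb P^1(\mathbb F_p)$ holds for all large primes. For arbitrary poles it holds for a positive density of primes, by Chebotarev's theorem.

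The underlying Gowers norm estimate does not need independence.

**Theorem 3.** *Let $D=1$. Suppose that either all the differences $a_i-a_j$ $(i\ne j)$ have a common pole, or $|S|=2$ and the differences $a_k-a_j$ $(j<k)$ have a common pole. Then, for some $s=O(1)$ and all $1$-bounded $f_i$,*
$$|\Lambda(f_0,\dots,f_k)|\ll\|f_k\|_{U^s}^c+q^{-c}.$$

Rational terms can also be added to an arbitrary polynomial progression.

**Theorem 4.** *Let $D=1$ and $S=\{0,\infty\}$. Let $Q_0=0,Q_1,\dots,Q_m\in\mathcal L$ be any polynomials, and let $P_1,\dots,P_k\in\mathcal L$ have linearly independent principal parts at $0$. For $1$-bounded functions,*
$$\mathbb E_{x,y}\prod_jg_j(x+Q_j(y))\prod_if_i(x+P_i(y))=\Big(\mathbb E_{x,y}\prod_jg_j(x+Q_j(y))\Big)\prod_i\mathbb Ef_i+O(q^{-c}).$$

By the counting form of Szemerédi's theorem, every subset of $\mathbb F_p$ of fixed positive density therefore contains, for large $p$,
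$$x,\ x+y,\ \dots,\ x+my,\ x+1/y,\ \dots,\ x+1/y^k.$$

Finally, three poles behave differently from two. Put $w_r=1/(y-r)$ and
$$(P_0,P_1,P_2,P_3)=(0,\ w_2+w_3,\ w_1+w_3,\ w_1+w_2).\tag{2}$$
This family is independent for $p>3$. In the $\mathbb F_2$-vector space with basis $\{[x]:x\in\mathbb F_p\}$, set
$$\kappa(x,y)=\sum_{i=0}^3[x+P_i(y)],\qquad\square(h)=\sum_{\omega\in\{0,1\}^s}[\omega\cdot h].$$

**Theorem 5.** *For all $s,L\ge1$, the proportion of $h\in\mathbb F_p^s$ for which $\square(h)$ is a sum of at most $L$ elements $\kappa(x,y)$ is $O_{s,L}(1/p)$.*

Informally, a proof of $U^s$ control by boundedly many Cauchy–Schwarz steps and changes of variables builds a typical cube from boundedly many copies of the pattern. Theorem 5 shows that for (2) this cannot be done.

I do not settle the problem for all independent rational functions. The pattern (2), the shifts $1/(y+1),\dots,1/(y+k)$ for $k\ge3$, and poles outside $\mathbb P^1(\mathbb F)$ are not covered. The exponent $c$ is very small and does not improve those of [HL, L] for three terms.

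### Method

Put $y=v/u$. Then $1/(y-\alpha)=u/(v-\alpha u)$ is linear along the direction $(1,\alpha)$, so each pole has its own direction for Weyl differencing. Ordinary PET induction does not handle this, because differencing for one pole multiplies the terms attached to the others. Lemma 7 overcomes this by differencing all terms at once. Sections 3 and 4 contain the main new argument. Section 5 adapts known degree-lowering methods.

## 2. Preliminaries

We may assume that $q$ is large. Fix a nontrivial additive character $\psi$ of $\mathbb F$.

When a proof starts from an average of modulus $\delta$, the notation $X\gtrsim1$ means $X\ge c\delta^C$. We may always assume $\delta\ge C'q^{-c'}$ for suitable constants, since otherwise the desired bound holds. Errors $O(q^{-c})$ can then be absorbed. Every argument has boundedly many steps.

Let $\mathcal C$ denote conjugation. Put $\Delta_hf(x)=f(x+h)\overline{f(x)}$, and iterate this when $h$ is a tuple. For subspaces $H_1,\dots,H_s$, the box norm is given by
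$$\|f\|_{H_1,\dots,H_s}^{2^s}=\mathbb E_{h\in H_1\times\dots\times H_s}\mathbb E_x\Delta_hf(x)=\mathbb E_{h\in H_1\times\dots\times H_{s-1}}\|E_{H_s}\Delta_hf\|_2^2.$$
It is symmetric in the $H_i$, is at least $|\mathbb Ef|$, and does not decrease when a subspace is appended. We write $U^s(V)$ when all $H_i=V$.

We use the standard box Cauchy–Schwarz inequality. Let $h=(h_1,\dots,h_r)$ range over a product set, and let $b_i(\theta,h)$ be $1$-bounded and independent of $h_i$. Then
$$\Big|\mathbb E_{\theta,h}\Psi(\theta,h)\prod_{i=1}^rb_i(\theta,h)\Big|^{2^r}\le\Big|\mathbb E_{\theta,h^0,h^1}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}\Psi(\theta,h^\omega)\Big|,\tag{3}$$
where $h^\omega=(h_1^{\omega_1},\dots,h_r^{\omega_r})$.

We also use Weil's bound (see [Bo]). If $\rho\in\mathbb F(y)$ is nonconstant and has $O(1)$ poles, each of order at most $d<p$, then
$$|\mathbb E_y\psi(\rho(y))|\ll q^{-1/2}.\tag{4}$$

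Following Bergelson [Be], the *weight* of a finite list of vector-valued polynomials is $(n_d,\dots,n_1)$, where $n_e$ counts the distinct leading coefficients of the members of degree $e$. Consider the following operation.

> **Reduction.** Discard the constant members. Replace each remaining member by two of its translates in the variable. Then subtract a member of least degree from the whole list.

Unless all members are constant, this lowers the weight lexicographically. It at most doubles the length of the list. The possible sequences of weights thus form a finitely branching tree with no infinite branch. By König's lemma, the list becomes empty after a number of reductions bounded in terms of $d$ and its initial length.

The next lemma is standard PET induction.

**Lemma 6.** *Let $b_0,\dots,b_m$ be polynomials of degree at most $d$ with coefficients in a finite $\mathbb F$-vector space, and let the $f_j$ be $1$-bounded.*

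*(a) If $m\ge1$ and $b_0-b_j$ is nonconstant for all $j\ge1$, there are lines $H_1,\dots,H_s$, with $1\le s=O(1)$, such that*
$$\Big|\mathbb E_{x,t}\prod_jf_j(x+b_j(t))\Big|\ll\|f_0\|_{H_1,\dots,H_s}^c+q^{-c}.$$
*The lines may depend on the functions.*

*(b) If $\rho\in\mathcal L$ has a finite pole, then $\big|\mathbb E_{x,t}\psi(\rho(t))\prod_jf_j(x+b_j(t))\big|\ll q^{-c}$.*

*Proof.* (a) Translate $x$ by the $b_j$ that maximizes $\deg(b_0-b_j)$. Now $b_0$ has maximal degree $e\ge1$.

Suppose $e=1$, and let $u_j$ be the linear coefficient of $b_j$. Substitute $t=t_1+\dots+t_m$ and translate $x$ by $-\sum_{j\ge1}t_ju_j$. The factor $f_j$ no longer depends on $t_j$. So (3) gives the claim with $H_j=\mathbb F(u_0-u_j)$.

Suppose $e\ge2$. Cauchy–Schwarz in $x$ removes the constant members and replaces each other $b_j$ by $b_j(t)$ and $b_j(t+h)$, averaged over $h$. Since $2\le e<p$, each $b_0(t)-b_j(t+h)$ is constant for at most one $h$. Fix $h$ outside these values for which the average is $\gtrsim1$.

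Among the members other than $b_0$ of least degree, choose $b_*$ maximizing $\deg(b_0-b_*)$, and subtract it from the list by translating $x$. The new $b_0$ again has maximal degree, and it differs nonconstantly from every other member. We have performed a reduction, so we reach $e=1$ in $O(1)$ steps.

(b) Perform reductions by the same Cauchy–Schwarz step. Each one replaces $\rho(t)$ by $\rho(t)-\rho(t+h)$. Choose $h$ not to be a difference of two finite poles of $\rho$, so that a finite pole remains. When all the polynomials are constant, (4) applies. ∎

## 3. Simultaneous differencing

The following inequality imitates fraction-free Gaussian elimination. The maps $A_j$ are arbitrary.

**Lemma 7.** *Let $m\ge1$ and $L=2^m$. There is a set of distinct words $W=W_0\sqcup\dots\sqcup W_m\subset\{0,\dots,m\}^L$ such that, for all $A_j:\mathbb F\to G$ and $g_j:G\times\mathbb F\to\mathbb C$,*
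$$\Big|\mathbb E_{x,t}\prod_{j=0}^mg_j(x+A_j(t),t)\Big|^{2^{L-1}}\le\mathbb E_x\mathbb E_{\mathbf t\in\mathbb F^L}\prod_{w\in W}g_w\Big(x+\sum_{l=1}^LA_{w_l}(t_l),\ \mathbf t\Big).$$
*Here, with indices $l,l'$ depending on $w$:*

1. *For $w\in W_0$, $g_w(x,\mathbf t)$ is $g_0(x,t_l)$ or its conjugate, and both cases occur.*
2. *For $w\in W_j$ with $j\ge1$, $g_w(x,\mathbf t)=g_j(x,t_l)\overline{g_j(x,t_{l'})}$.*
3. *The words in $W_0$ are permutations of one another.*

*Proof.* Begin with the one-letter words $0,\dots,m$, giving the word $j$ colour $j$. At each stage the integrand $\Psi$ is a product indexed by words, as in the statement.

We define *splitting position $l$ with pivot $j$*. Translate $x$ by $-A_j(t_l)$, apply Cauchy–Schwarz to duplicate $t_l$, and translate $x$ by $A_j(t_l)+A_j(t_l')$. Suppressing the other variables, this gives
$$|\mathbb E\,\Psi(x,t_l)|^2\le\mathbb E\,\Psi(x+A_j(t_l'),t_l)\,\overline{\Psi(x+A_j(t_l),t_l')}.$$
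A word with letter $a$ in position $l$ has two children of the same colour, in which $a$ becomes $(a,j)$ and $(j,a)$. The first child carries the old function. The second carries its conjugate, with $t_l'$ in place of $t_l$.

Children of different words are different. The two children of one word coincide exactly when $a=j$. In that case we merge them and multiply their functions.

Perform rounds $j=1,\dots,m$. In round $j$, split once, with pivot $j$, each of the $2^{j-1}$ positions present at the start of the round. We claim that at the start of round $j$:

- a word of colour $i\in\{0,j,\dots,m\}$ contains $i$ exactly once, say in position $l$, carries $g_i(\cdot,t_l)$ or its conjugate, and has all its other letters in $\{1,\dots,j-1\}$;
- a word of colour $1\le i<j$ uses only letters in $\{1,\dots,j-1\}$ and carries a function of the form in item 2.

This holds for $j=1$. During round $j$, merging happens only in colour $j$, and exactly once along each line of descent, namely when the position holding the original letter $j$ is split. It produces a function of the form in item 2. This proves the claim by induction.

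There are $L-1$ splittings in all. A final word of colour $0$ has one letter $0$ and $2^{j-1}$ letters $j$ for each $j\ge1$. Items 1–3 follow. ∎

## 4. Box norm control

Let $N\subset G$ be a subspace. For $\beta\in S$, partition the indices of a family $(a_j)$ into classes, putting $i$ and $j$ together when $a_i-a_j$, taken modulo $N$, has no pole at $\beta$.

Call $i$ *exposed modulo $N$* if, for some $\beta\in S$:

- $\{i\}$ is a class; and
- for each class $J$ there is $\alpha_J\in S\setminus\{\beta\}$ such that the $G$-valued differences $a_j-a_{j'}$, $j,j'\in J$, have no pole other than $\alpha_J$.

When $N=0$ we simply say *exposed*.

**Proposition 8.** *Let $k\ge1$ be exposed modulo $N$ in $(a_0=0,a_1,\dots,a_k)$. Let the $f_i$ be $1$-bounded, with $f_k$ invariant under $N$. For each $x\in G$, let $\rho_x\in\mathcal L$ be arbitrary. Then there are subspaces $H_1,\dots,H_s\supsetneq N$, with $1\le s=O(1)$, such that*
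$$\Big|\mathbb E_{x,y}\psi(\rho_x(y))\prod_{i=0}^kf_i(x+a_i(y))\Big|\ll\|f_k\|_{H_1,\dots,H_s}^c+q^{-c}.$$

Theorem 3 follows by taking $D=1$, $N=0$ and $\rho_x=0$.

*Proof.* A Möbius change of $y$ alters the average by $O(1/q)$. So assume $\beta=\infty$ and $S=\{\infty,\alpha_1,\dots,\alpha_n\}$. After translating the functions, partial fractions give
$$a_i(y)=B_i(y)+\sum_{r=1}^nC_{i,r}\Big(\frac1{y-\alpha_r}\Big),$$
where $B_i$ and $C_{i,r}$ are polynomials of degree at most $d$ with no constant term. Write $f=f_k$. When evaluating fractions below we use $1/0=0$.

**Step 0: the averages we keep track of.** A *chart* is an $\mathbb F$-vector space $Z$ with marked vectors $e_1,\dots,e_n$ and a marked subspace $T$. We use two kinds of maps $Z\to G$.

Let $\mathcal P_r$ consist of the maps $Q$ for which $t\mapsto Q(z+te_r)$ is a polynomial of degree at most $d$ for every $z$. We view $Q$ as a polynomial in $t$ whose coefficients are functions of $z$. This defines its degree $\deg_rQ$, with $\deg_r0=-1$, and its leading coefficient, which is an $e_r$-invariant function. Lists in $\mathcal P_r$ therefore have weights.

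Let $\mathcal B$ consist of sums of expressions $B(\ell(z)/\lambda(z))$. Here $B$ is a $G$-valued polynomial of degree at most $d$, and $\ell,\lambda$ are linear forms with $\lambda|_T=0$ and $\lambda(e_r)=1$ for all $r$. For such a sum $b$, define its derivative along $T$, modulo $N$, by
$$\partial b(z;\tau)=\sum B'\Big(\frac{\ell(z)}{\lambda(z)}\Big)\frac{\ell(\tau)}{\lambda(z)}\pmod N.$$
This is a formal rational function of $(z,\tau)\in Z\times T$. Since $\lambda(e_r)=1$,
$$\partial b(z+te_r;\tau)\ \text{ vanishes at }t=\infty,\text{ as a rational function of }t.\tag{5}$$

A *state* is an average
$$\mathbb E_{x\in G,\,z\in Z}\prod_{j=0}^mg_j(x+A_j(z),z),\qquad m\ge1,$$
of modulus $\gtrsim1$, with the following properties.

- $A_j=b_j+\sum_rR_{j,r}$, where $b_j\in\mathcal B$, $R_{j,r}\in\mathcal P_r$, and $\partial b_0,\dots,\partial b_m$ are distinct.
- $g_0(x,z)=f(x)$.
- For $j\ge1$, $g_j(x,z)=\prod_{Q\in\mathcal Q_j}\phi_Q(x+Q(z))$, where the $\phi_Q$ are $1$-bounded and $\mathcal Q_j$ is a list in a single $\mathcal P_r$. We call $g_j$ a *cluster of type $r$*.

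All dimensions, list lengths and numbers of summands will be $O(1)$.

**Step 1: the first state.** Substitute $y=v/u$ with $(u,v)$ uniform in $\mathbb F^2$. At a cost of $O(1/q)$, this replaces $a_i(y)$ by
$$\tilde a_i(u,v)=B_i(v/u)+\sum_rC_{i,r}\Big(\frac u{v-\alpha_ru}\Big).$$
The first summand is polynomial along $e_0=(0,1)$, and the summand $C_{i,r}$ is polynomial along $e_r=(1,\alpha_r)$. Decompose $\rho_x$ in the same way.

Let $\varepsilon_1,\dots,\varepsilon_M$ list each of $e_0,\dots,e_n$ exactly $d+1$ times. Differencing in all these directions annihilates the phase $\rho_x$. For fixed $x$, discard $f_0(x)$ and bound the average over $(u,v)$ by its box norm along the lines $\mathbb F\varepsilon_j$. Averaging over $x$ gives
$$\mathbb E_x\mathbb E_{z\in Z}\prod_{\omega\in\{0,1\}^M}\prod_{i=1}^k\mathcal C^{|\omega|}f_i\big(x+\tilde a_i(u_\omega,v_\omega)\big)\gtrsim1.\tag{6}$$
Here $z=(u,v,h)\in Z=\mathbb F^2\times\mathbb F^M$ and $(u_\omega,v_\omega)=(u,v)+\sum_j\omega_jh_j\varepsilon_j$.

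Make $Z$ a chart using the vectors $(e_r,0)$, $r\ge1$, and $T=\bigcap_\omega\ker u_\omega$. The free coordinates on $T$ are $v$ and those $h_j$ with $\varepsilon_j=e_0$. The map $b_{i,\omega}=B_i(v_\omega/u_\omega)$ lies in $\mathcal B$, and
$$\partial b_{i,\omega}=B_i'\Big(\frac{v_\omega(z)}{u_\omega(z)}\Big)\frac{v_\omega(\tau)}{u_\omega(z)}\pmod N.$$
Since $p>d$, this vanishes exactly when $i$ is in the class of $0$. Likewise $\partial b_{i,\omega}=\partial b_{i',\omega}$ exactly when $i$ and $i'$ are in the same class.

Suppose $\partial b_{i,\omega}=\partial b_{i',\omega'}$ with $\omega\ne\omega'$. We claim that both sides vanish.

- If $\omega$ and $\omega'$ differ at some $j$ with $\varepsilon_j=e_0$, then $v_\omega$ and $v_{\omega'}$ are linearly independent on $T$, which gives the claim.
- Otherwise $u_\omega$ and $u_{\omega'}$ are not proportional. The two denominators are then coprime, so both sides are polynomials. They are homogeneous of degree $-1$ in $z$, so they are zero.

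Group the factors of (6) by the value of $\partial b_{i,\omega}$. A group with nonzero value comes from one class $J$ and one $\omega$. The group with value zero comes from the class $J$ containing $a_0=0$, whose members have no pole other than $\alpha_J$. In both cases the differences of the shifts in the group lie in $\mathcal P_r$, where $\alpha_r=\alpha_J$.

Take one shift from each group as its $A_j$. Each factor $(k,\omega)$ forms a group by itself, and we take $(k,0)$ for $g_0$. Thus (6) is a state.

**Step 2: the $r$-step.** We describe an operation that takes a state to a new state.

The average is linear in each occurrence of a function $\phi_Q$. We may therefore replace these functions, one at a time, by functions of modulus exactly $1$, without decreasing the modulus of the average. We leave $g_0$ unchanged.

Apply Lemma 7 on each line $z+\mathbb Fe_r$, and average over $z$ using Jensen's inequality. The new chart is $Z\times\mathbb F^L$, with marked vectors $(e_{r'},0)$ and subspace $T\times0$. Pullback by
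$$\pi_l(z,\mathbf t)=z+t_le_r$$
preserves $\mathcal B$, each $\mathcal P_{r'}$, and all degrees. The new shifts are $A_w=\sum_lA_{w_l}\circ\pi_l$.

Their derivatives are distinct. Indeed, suppose that
$$\sum_l(\partial b_{w_l}-\partial b_{w'_l})(z+t_le_r;\tau)=0.$$
Only the $l$th summand involves $t_l$, so it is constant in $t_l$. By (5) it is zero. Hence $w_l=w'_l$ for every $l$.

The words of $W_0$ carry $f$ or $\bar f$, and there are at least two of them. Take one carrying $f$ as the new $g_0$. Regard the others as clusters whose list is $\{0\}$.

A word of $W_j$, $j\ge1$, carries
$$\prod_{Q\in\mathcal Q_j}\phi_Q(x+Q\circ\pi_l)\,\overline{\phi_Q(x+Q\circ\pi_{l'})}.$$
We call this a *child* of $g_j$. It is a cluster of the same type. The factors for which $Q$ is $e_r$-invariant cancel, since $|\phi_Q|=1$. If none remain, delete the child.

If a surviving child has type $r$, choose a member of its list of least degree, subtract it from the list, and add it to the $\mathcal P_r$-part of $A_w$. This does not change the integrand. The maps $Q\circ\pi_l$ and $Q\circ\pi_{l'}$ have the same leading coefficient as $Q$. So, just as in a reduction, the child has smaller weight than its parent, and its list is at most twice as long.

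The result is again a state.

**Step 3: removing the clusters.** An $r$-step reduces every cluster of type $r$ at the same time. After $O(1)$ such steps, no descendants of the original clusters of type $r$ remain. Do this for $r=1,\dots,n$ in turn.

Clusters with list $\{0\}$ have no surviving children. We therefore reach a state in which every $g_j$ is $f$ or $\bar f$. Further steps preserve this property, because only the words of $W_0$ survive.

**Step 4: removing the finite poles.** Suppose that all $R_{j,r}$ have $\deg_r\le e$, where $e\ge0$. After an $r$-step they are replaced by
$$R_{w,r}=\sum_lR_{w_l,r}\circ\pi_l,\qquad w\in W_0.$$
The words of $W_0$ are permutations of one another. Hence these maps all have the same coefficient in degree $e$. Subtract one of them from all the shifts by translating $x$. Now all have $\deg_r\le e-1$, and the maximal degrees for $r'\ne r$ have not increased.

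After $d+1$ steps for each $r$, all the $R_{j,r}$ vanish. We obtain
$$\Big|\mathbb E_{x,z}\prod_{j=0}^mg_j(x+b_j(z))\Big|\gtrsim1,\qquad g_0=f,\quad g_j\in\{f,\bar f\},\quad m\ge1,$$
with the $\partial b_j$ distinct.

**Step 5: conclusion.** This average descends to $G/N$. Replace $z$ by $z+t\tau$ and average over $t\in\mathbb F$ and $\tau\in T$.

By the Schwartz–Zippel lemma, outside an $O(1/q)$ proportion of pairs $(z,\tau)$, no denominator vanishes and the vectors $\partial b_j(z;\tau)$ are distinct. Fix such a pair for which the average over $x,t$ has modulus $\gtrsim1$.

The denominators are constant along $T$. So the maps $t\mapsto b_j(z+t\tau)$ are polynomials of degree at most $d$, with distinct linear coefficients modulo $N$. Apply Lemma 6(a) in $G/N$, and let $H_1,\dots,H_s$ be the preimages of the resulting lines. ∎

## 5. Degree lowering

This section uses degree lowering and dual–difference interchange [P, PP], their multidimensional form [K], and the idea of seminorm smoothing [FK].

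A *$V$-eigenfunction* is a $1$-bounded function $g$ satisfying
$$g(x+v)=g(x)\psi(\xi(x)v)\qquad(v\in V)$$
for some $V$-invariant map $\xi:G\to V^*$, called its frequency. Such functions are closed under products, translation and conjugation, and $E_Vg=g1_{\xi=0}$.

**Lemma 9.** *Let $N,V\subset G$ be subspaces and $(\Phi_y)$ a family of $1$-bounded functions on $G$. Assume the following.*

*(a) For each $1$-bounded $N$-invariant $f$, there are $H_1,\dots,H_s\supsetneq N$, with $1\le s=O(1)$, such that*
$$|\mathbb E_{x,y}\Phi_y(x)f(x)|\ll\|f\|_{H_1,\dots,H_s}^c+q^{-c}.$$

*(b) Let $\Phi_y'$ be any product of translates of $\Phi_y$ and $\overline{\Phi_y}$, with translations independent of $y$. Let $g$ be a $V$-eigenfunction, or a $1$-bounded function invariant under a subspace strictly containing $N$. Then*
$$|\mathbb E_{x,y}\Phi'_y(x)g(x)|\le\|E_Vg\|_1+O(q^{-c}).$$

*Then $\mathbb E_{x,y}\Phi_y(x)(f-E_Vf)(x)=O(q^{-c'})$ for every $1$-bounded $N$-invariant $f$.*

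*Proof.* Let $\delta$ be the modulus of the last average. For $\theta=(y,\nu,v)$ with $\nu\in N$ and $v\in V$, put
$$F_\theta(x)=\tfrac12\big(\Phi_y(x+\nu)-\Phi_y(x+\nu+v)\big),\qquad F=\mathbb E_\theta F_\theta=\tfrac12(1-E_V)E_N\,\mathbb E_y\Phi_y.$$
Then $F$ is $1$-bounded and $N$-invariant, and $E_VF=0$. Since $(1-E_V)E_N$ is an orthogonal projection,
$$\mathbb E_{x,y}\Phi_y\bar F=2\|F\|_2^2\ge\delta^2/2.$$
By (a), $\|F\|_{H_1,\dots,H_s}\gtrsim1$ for some $H_j\supsetneq N$. We will deduce $\|E_VF\|_2\gtrsim1$, a contradiction.

*Interchange.* Let $h$ range over a product of $r$ subspaces, and write $\sigma h=h_1+\dots+h_r$. Let the $1$-bounded functions $g_h$ be either all $V$-eigenfunctions, or all invariant under one subspace $H\supsetneq N$. Put $g_{h^0,h^1}=\prod_\omega\mathcal C^{|\omega|}g_{h^\omega}$. Then
$$|\mathbb E_{h,x}\Delta_hF(x)g_h(x)|\gtrsim1\quad\Longrightarrow\quad\mathbb E_{h^0,h^1}\|E_Vg_{h^0,h^1}\|_1\gtrsim1.\tag{7}$$
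To see this, expand the factor $F(x+\sigma h)$ of $\Delta_hF(x)$ as an average over $\theta$. Every other factor of $\Delta_hF(x)$ omits some $h_i$. So (3) gives
$$\Big|\mathbb E_{h^0,h^1,\theta,x}\,g_{h^0,h^1}(x)\prod_\omega\mathcal C^{|\omega|}F_\theta(x+\sigma h^\omega)\Big|\gtrsim1.$$
For fixed $h^0,h^1,\nu,v$, the last product is an average of functions $\pm\Phi'_y$. Now (b) gives (7).

*Replacing $H_s$ by $V$.* Take $h\in H_1\times\dots\times H_{s-1}$ and $g_h=\overline{E_{H_s}\Delta_hF}$. By (7) and Cauchy–Schwarz, we can fix $h^1$ so that
$$\mathbb E_{h,x}\,g_{h,h^1}(x)u_h(x)\gtrsim1,\qquad u_h=\overline{E_Vg_{h,h^1}}.$$
All the factors here are $H_s$-invariant. We may therefore replace the factor $g_h$ of $g_{h,h^1}$ by $\overline{\Delta_hF}$. Apart from $\overline{F(x+\sigma h)}$ and $u_h(x)$, each factor then omits some $h_i$. Conjugating and applying (3) gives
$$\big|\mathbb E_{h,h',x}\,\Delta_{h-h'}F(x+\sigma h')\,U_{h,h'}(x)\big|\gtrsim1,$$
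where $U_{h,h'}$ is $1$-bounded and $V$-invariant. Hence $\mathbb E_h\|E_V\Delta_hF\|_2^2\gtrsim1$. That is, $\|F\|_{H_1,\dots,H_{s-1},V}\gtrsim1$.

This argument used no property of $H_1,\dots,H_{s-1}$. By symmetry we can repeat it for each $H_j$, obtaining $\|F\|_{U^s(V)}\gtrsim1$.

*Lowering $s$.* Suppose $s\ge2$, and let $h\in V^{s-2}$. On each coset of $V$, choose $\xi_h(x)\in V^*$ to maximize the modulus of
$$\chi_h(x)=\mathbb E_{v\in V}\Delta_hF(x+v)\psi(-\xi_h(x)v).$$
Then $\chi_h$ is a $V$-eigenfunction with frequency $\xi_h$. Parseval's identity on each coset gives
$$\mathbb E_{h,x}\Delta_hF\,\overline{\chi_h}=\mathbb E_h\|\chi_h\|_2^2\ge\|F\|_{U^s(V)}^{2^s}\gtrsim1.$$
By (7),
$$\mathbb E_{h^0,h^1,x}\,|\chi_{h^0}(x)|\;1\Big[\sum_\omega(-1)^{|\omega|}\xi_{h^\omega}(x)=0\Big]\gtrsim1.$$
Fix a suitable $h^1$ and write $h=h^0$. The condition in brackets says $\xi_h(x)=\zeta(x,h)$, where $\zeta$ is a sum of $V$-invariant functions, each independent of some $h_i$. (If $s=2$, then $\zeta=0$.) Consequently
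$$\mathbb E_{h,x,v}\,\Delta_h\Delta_vF(x)\psi(-\zeta(x,h)v)=\mathbb E_{h,x}\big|\mathbb E_v\Delta_hF(x+v)\psi(-\zeta(x,h)v)\big|^2\gtrsim1.$$
Inequality (3) removes the phase on the left and yields $\|F\|_{U^{s-1}(V)}\gtrsim1$. Iterating, we reach $\|E_VF\|_2=\|F\|_{U^1(V)}\gtrsim1$, as required. ∎

## 6. The counting theorems

Call $a_1,\dots,a_k$ *tame* if the following holds. For every subspace $N$ and every nonempty $I\subset\{i:V_i\not\subset N\}$, the $G/N$-valued family $(a_i\bmod N)_{i\in I\cup\{0\}}$ has an exposed index in $I$.

**Lemma 10.** *The families in Theorem 1 are tame.*

*Proof.* In cases (B) and (C), all classes at the specified point are singletons.

In case (A), form a bipartite multigraph. Its vertices on the two sides are the distinct principal parts, modulo $N$, at the two points of $S$. Each $i\in I\cup\{0\}$ gives an edge joining the two principal parts of $a_i$.

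The alternating sum of the $a_i$ around a cycle has no poles modulo $N$, so it is constant modulo $N$. The cycle contains some $i\in I$. Applying a functional that vanishes on $N$ but not on $V_i$ contradicts independence.

The graph is therefore a forest with at least two edges. At least two of its edges meet a leaf, so one such edge lies in $I$. Its index is exposed: take $\beta$ to be the point on the side of the leaf, and every $\alpha_J$ to be the other point of $S$. ∎

Theorem 1 is thus a special case of the following.

**Theorem 11.** *Formula (1) holds for every tame independent family.*

*Proof.* As in [K, HS], we induct through cases in which some functions are eigenfunctions or have extra invariance. Fix $I\subset\{1,\dots,k\}$ and subspaces $N_i$ for $i\in I$. Call a tuple of $1$-bounded functions *admissible* if $f_i$ is $N_i$-invariant for $i\in I$, and $f_i$ is a $V_i$-eigenfunction for $i\notin I\cup\{0\}$.

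We prove (1) for admissible tuples by induction on
$$\sum_{i\in I}(1+\operatorname{codim}N_i),$$
uniformly in the subspaces. The theorem is the case $I=\{1,\dots,k\}$, $N_i=0$.

If $\xi_i$ denotes the frequency of $f_i$, then
$$\prod_{i\notin I\cup\{0\}}f_i(x+a_i(y))=\psi(\rho_x(y))\prod_{i\notin I\cup\{0\}}f_i(x),\qquad\rho_x=\sum_{i\notin I\cup\{0\}}\xi_i(x)a_i\in\mathcal L.\tag{8}$$
Suppose $I$ is empty. By independence, $\rho_x$ is nonconstant unless all the $\xi_i(x)$ vanish. So (1) follows from (4).

Now let $I$ be nonempty. If $V_i\subset N_i$ for some $i\in I$, then $f_i$ is an eigenfunction of frequency zero, and we remove $i$ from $I$. So assume this does not happen.

Let $N$ be one of the $N_i$ of least dimension, and put $I'=\{i\in I:N_i=N\}$. By tameness, some index in $I'$ is exposed in $(a_i\bmod N)_{i\in I'\cup\{0\}}$, at a point $\beta$. Relabel so that this index is $k$. We apply Lemma 9 with this $N$, with $V=V_k$, and with
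$$\Phi_y(x)=\prod_{i<k}f_i(x+a_i(y)-a_k(y)),\qquad\text{so that}\qquad\mathbb E_{x,y}\Phi_yf=\Lambda(f_0,\dots,f_{k-1},f).$$

To check (a), let $f$ be $N$-invariant. Adding an $N_i$-valued function to $a_i$, for $i\in I$, does not change $\Lambda(f_0,\dots,f_{k-1},f)$. We use this freedom in two ways.

- For $i\in I'$, replace $a_i$ by its projection along $N$ onto a fixed complement of $N$.
- For $i\in I\setminus I'$, minimality of $N$ gives $\nu_i\in N_i\setminus N$. Fix $\phi\in\mathcal L$ with a pole at $\beta$, and add $\lambda_i\phi\nu_i$ to $a_i$. Choose the scalars $\lambda_i$ successively so that each such $i$ is a singleton class at $\beta$ modulo $N$. Each index already treated excludes at most one value of $\lambda_i$.

In the modified family indexed by $I\cup\{0\}$, the index $k$ is exposed modulo $N$. By (8), Proposition 8 gives (a).

To check (b), note that admissibility is preserved by products, translation and conjugation. Thus $\mathbb E_{x,y}\Phi_y'g=\Lambda(f_0',\dots,f_{k-1}',g)$, where each $f_i'$ satisfies the same condition as $f_i$. The function $g$ is either a $V_k$-eigenfunction or invariant under a larger subspace than $N_k$. So the induction hypothesis applies, and its main term has modulus at most $\|E_Vg\|_1$.

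By Lemma 9 we may replace $f_k$ by $E_{V_k}f_k$ at a cost of $O(q^{-c})$. This function is a $V_k$-eigenfunction, so the induction hypothesis completes the proof. ∎

*Proof of Corollary 2.* We use the standard Hölder argument (see, for example, [HS]). With the convention $0/0=0$, we have $\mathbb E(1_A/E_{V_i}1_A)\le1$. Hence
$$\alpha^{k+1}\le\mathbb E\Big(1_A\prod_iE_{V_i}1_A\Big)\prod_i\mathbb E\frac{1_A}{E_{V_i}1_A}\le\mathbb E\Big(1_A\prod_iE_{V_i}1_A\Big).$$
Now apply (1). The differences $a_i-a_j$ are nonconstant, so only $O(1)$ values of $y$ give repeated points. ∎

*Proof of Theorem 4.* Take $V=G=\mathbb F$, so that eigenfunctions are multiples of characters. Induct on the number of the $f_i$ that are not eigenfunctions.

Suppose this number is zero. If all the frequencies $\xi_i$ vanish, the formula is trivial. Otherwise the main term is zero and $\sum_i\xi_iP_i$ has a pole at $0$, so Lemma 6(b) applies.

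Now suppose that $f_k$, say, is not an eigenfunction. At $\beta=0$, each $P_i$ is a singleton class. The remaining class consists of the $Q_j$, which have no pole other than $\infty$. So $P_k$ is exposed.

Apply Lemma 9 with $N=0$, taking $\Phi_y$ to be the product of the other factors translated by $-P_k(y)$. Proposition 8 gives (a), and the induction hypothesis gives (b). We may thus replace $f_k$ by $\mathbb Ef_k$ and apply the induction hypothesis again. ∎

## 7. The obstruction

*Proof of Theorem 5.* An identity
$$\square(h)=\sum_{j=1}^l\kappa(x_j,y_j),\qquad l\le L,$$
says that the $2^s+4l$ points involved can be grouped into equal pairs. There are $O_{s,L}(1)$ choices of $l$ and of the pairing. Fix one. Its equations generate an ideal $I$ in
$$\mathbb Z\big[h_1,\dots,h_s,\ x_j,\ y_j,\ (y_j-r)^{-1}:\ 1\le j\le l,\ 1\le r\le3\big].$$
It suffices to show that $I$ contains a nonzero element of $\mathbb Z[h]$. That polynomial vanishes at every $h\in\mathbb F_p^s$ arising from this pairing, and the Schwartz–Zippel lemma then gives the bound.

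Suppose it does not. Then $I$ lies in a prime ideal disjoint from $\mathbb Z[h]\setminus\{0\}$. So the identity holds in some field $K\supset\mathbb Q(h_1,\dots,h_s)$, with the $h_i$ algebraically independent.

By Chevalley's extension theorem, the valuation $-\deg$ on $\mathbb Q(h)$ extends to $K$. Let $\mathcal O$ be its valuation ring and $\mathfrak m$ the maximal ideal. Then $\mathcal O$ contains $\mathbb Q$, but contains no nonzero $\mathbb Q$-linear form in $h$. Push the identity forward along the additive quotient map $K\to K/\mathcal O$.

The points $\omega\cdot h$ remain distinct, so $\square(h)$ has nonzero image.

On the other hand, $w_r(y)\notin\mathcal O$ means $y-r\in\mathfrak m$, which can happen for at most one $r$. Each $w_r$ occurs in exactly two of the four shifts in (2). Hence the four points $x+P_i(y)$ coincide in pairs modulo $\mathcal O$, and every $\kappa(x,y)$ has image zero. This is a contradiction. ∎

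The same proof applies to the shifts $0,\ y,\ 1/y,\ y+1/y$, since a valuation ring contains $y$ or $1/y$. Neither this family nor (2) has an exposed index. Theorem 5 does not disprove (1) for the pattern (2), and that question remains open.
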